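# Entropy and informational variance classify Bernoulli shifts under finitary isomorphisms with fractional moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Two Bernoulli shifts on $\mathbb Z^d$ with the same entropy and the same informational variance admit a finitary isomorphism whose coding radii, in both directions, have finite moments of every order below $d$. For $d=1$ this completes the classification of Bernoulli shifts by moments of the coding length. It also answers a question of Harvey and Peres in the negative.

## 1. Results

Let $p$ be a finite probability vector with positive entries. Its *entropy* $H(p)$ and *informational variance* $V(p)$ are the mean and variance of the information $-\log p(X)$, where $X\sim p$. Let $B_d(p)$ be the i.i.d. field on $\mathbb Z^d$ with marginal $p$.

The *coding radius* $R_\phi(x)$ of a factor map $\phi$ is the least $n$ such that the restriction of $x$ to $[-n,n]^d$ determines $\phi(x)_0$, up to null sets. An isomorphism is a *$\theta$-isomorphism* if $R_\phi$ and $R_{\phi^{-1}}$ have finite $\theta$-th moments.

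**Previous results.** Suppose $H(p)=H(q)$.

- For $d=1$, Keane and Smorodinsky [6] constructed a finitary isomorphism. Schmidt [10], following Parry [9], showed that a $1$-isomorphism exists only if $q$ is a permutation of $p$.
- If a factor map $B_d(p)\to B_d(q)$ has $\mathbb E R_\phi^{d/2}<\infty$, then $V(p)=V(q)$. This is due to Harvey and Peres [3] for $d=1$ and to Gabor [1] for all $d$.
- For $d=1$, Gabor obtained an isomorphism with all moments below $1/2$ (see the introduction of [1]).
- For each $n$, Harvey and Peres [3] constructed a special dyadic pair that is $\theta$-isomorphic on $\mathbb Z$ for $\theta<1-1/(2n)$. Its information moments agree up to order $2n-1$.

Harvey and Peres asked, in the last section of [3], whether a factor map with $\mathbb E R_\phi^{1-1/k}<\infty$, for an integer $k>2$, forces
$$\sum_i p_i(\log p_i)^k=\sum_j q_j(\log q_j)^k .$$

**New results.**

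**Theorem 1.** *Let $d\ge1$ and $H(p)=H(q)$.*

*(a) If $V(p)=V(q)$, there is an isomorphism $\phi:B_d(p)\to B_d(q)$ with*
$$\mathbb P(R_\phi>n)+\mathbb P(R_{\phi^{-1}}>n)\le n^{-d+o(1)}.$$

*(b) With no assumption on the variances, there is one with the bound $n^{-d/2+o(1)}$.*

Part (a) is the main result. Part (b) extends Gabor's one-dimensional construction theorem to every dimension and shows that the threshold $d/2$ is sharp. With the obstructions above we obtain:

**Corollary 2.** *$B_d(p)$ and $B_d(q)$ are $\theta$-isomorphic exactly under the following conditions.*

| Range | Condition |
|---|---|
| $0<\theta<d/2$ | $H(p)=H(q)$ |
| $d/2\le\theta<d$ | $H(p)=H(q)$ and $V(p)=V(q)$ |
| $d=1,\ \theta\ge1$ | $q$ is a permutation of $p$ (Schmidt) |

We do not treat $\theta\ge d\ge2$.

**Corollary 3.** *The Harvey–Peres question has a negative answer for every $k>2$.*

*Proof.* Let $p$ have one entry $1/4$ and twelve entries $1/16$. Let $q$ have six entries $1/8$ and eight entries $1/32$. In base 2, their $k$-th information moments differ by $(5^k-3\cdot4^k+3\cdot3^k-2^k)/4$. This third difference vanishes for $k\le2$ and is positive for $k>2$. Apply Theorem 1(a). ∎

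**Method.** The starting point is Yu's nested formula for Strassen's transport problem [11]. To couple product measures, one couples the laws of their empirical measures and then applies a common random permutation. The outer coupling is built from limit theorems and a splitting of measures.

We need such couplings at all scales at once, each obeying the hard constraints imposed by the previous ones. Section 3 achieves this by iterating the nested construction with the dyadic quantile coupling of Komlós, Major and Tusnády [8]. The rare pieces that must be split off are absorbed exactly at later scales. Section 4 removes the auxiliary randomness, using Knuth–Yao sampling [7], bit supplies in the spirit of [2], and the "bits back" idea [4]. Section 5 uses markers and an intermediate shift, as in [5, 6].

Throughout, $\log=\log_2$, the constants $c,C>0$ may change from line to line, $\gamma_\sigma$ is the $N(0,\sigma^2)$ density, and $\Phi$ is the standard normal distribution function.

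## 2. A finite formulation

Index words of length $2^j$ by the leaves of a binary tree of height $j$. A *block* is the set of leaves below a node. Given a relation between words, a coordinate is *undetermined* by $x$ if two words related to $x$ differ there.

A *scheme* for finite laws $P,Q$ is a sequence of relations $G_j$ between words of length $2^j$ such that

- $G_j$ supports a coupling of $P^{\otimes2^j}$ and $Q^{\otimes 2^j}$;
- if $(x,y)\in G_j$, then their left halves lie in $G_{j-1}$, and so do their right halves.

Fix $c_0,C_0>0$. A law has *size* $m$ if its information takes at most $m^{C_0}$ values, all in $[c_0m,C_0m]$.

**Theorem 4.** *Let $P,Q$ have equal entropy and size $m\ge m_0(c_0,C_0)$. Put $\delta=0$ if $V(P)=V(Q)\ge1$, and $\delta=1/2$ otherwise. There is a scheme with the following property. For all $j$ and $\epsilon>0$, except with probability $2^{-j/\epsilon}$, a random word on either side leaves at most*
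$$2^{(\delta+\epsilon)j+C_\epsilon\log^3m}$$
*coordinates undetermined. The constant $C_\epsilon$ depends only on $\epsilon,c_0,C_0$.*

## 3. Coupling two coins

Fix $a,b\in(0,1)$, and put $\alpha=(a(1-a))^{-1/2}$ and $\beta=(b(1-b))^{-1/2}$. For binary words let
$$S(\xi)=\alpha\sum_i(\xi_i-a),\qquad T(\eta)=\beta\sum_i(\eta_i-b).$$
Fix an integer $j_0\ge C\log^3\max(\alpha,\beta)$, with $C$ large, and put $D_j=2^{2j_0+2j^{0.9}}$. All constants in this section are absolute.

**Proposition 5.** *There is a rule for labelling binary trees at random, from the leaves upwards. The two subtrees of a node receive independent labellings $z',z''$, and the node's label is drawn conditionally on them. Each labelling $z$ of height $j$ determines laws $P_z,Q_z$ on $\{0,1\}^{2^j}$ and a relation $R_z$ between their supports, such that:*

1. *At height $0$ the laws are Bernoulli$(a)$ and Bernoulli$(b)$. At positive height, averaging $P_z$ over the root label gives $P_{z'}\otimes P_{z''}$, and likewise for $Q_z$. Also $R_z\subset R_{z'}\times R_{z''}$, and $R_z$ supports a coupling of $P_z,Q_z$.*
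2. *Given $z',z''$, the logarithm of the number of root labels is at most $\min(Cj2^j,D_j)$.*
3. *Except with probability $2^{-j^{1.15}}$, the labelling is* good*, meaning that the following are all at most $D_j$: the logarithms of the two support sizes, the maximum of $|S(\xi)-T(\eta)|$ on $R_z$, and the number of coordinates undetermined by any word.*

### 3.1 Pairs and steps

We consider pairs of laws $(\mu,\nu)$ whose supports are finite arithmetic progressions of spacings $\alpha$ and $\beta$. Statements about $\mu,\alpha$ always apply to $\nu,\beta$ too. Let $W(\mu,\nu)$ be the uniform distance between the quantile functions. It is the least $M$ for which some coupling satisfies $|s-t|\le M$ almost surely.

A *pair* consists of two such laws with mean $0$ and equal variance, together with a *tolerance* $M\in[W(\mu,\nu),\infty]$. A *raw leaf* is the pair formed by the laws of $S$ and $T$ on one coordinate, with $M=\infty$.

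A *step* replaces pairs $(\mu_i,\nu_i,M_i)$ by one pair $(\mu_z,\nu_z,M_z)$ that depends on a random label $z$. It comes with maps $s\mapsto(s_i)$ and $t\mapsto(t_i)$, depending on $z$, such that:

- **(S1)** If $z$ is random and $s\sim\mu_z$, then $(s_i)\sim\bigotimes\mu_i$. Likewise for $t$.
- **(S2)** $\sum s_i=s+c_z$ and $\sum t_i=t+c_z$, with the same constant $c_z$.
- **(S3)** $|s-t|\le M_z$ implies $|s_i-t_i|\le M_i$ for all $i$.

The maps are *monotone* if all their coordinates are nondecreasing. In that case, moving $s$ by one spacing moves exactly one $s_i$ by one spacing.

Below, $k$ is large, $\alpha,\beta\le2^{\sqrt k}$, and $B=B_k=2^{k^{3/4}}$.

A *bath of level $k$* is a pair with variance $\sigma^2\in[0.99,1.01]\,2^k$ whose laws have, on their supports, the form
$$\mu(s)=\omega(s)\,\alpha\gamma_\sigma(s)\,\bigl(1+h(s/\sigma)+e(s)\bigr).\tag{1}$$
Here $h\in C^3(\mathbb R)$, and $\omega=1$ except at the two ends of the support, where $0<\omega\le1$. We require
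$$\|h'''\|_\infty\le (B^2+B)/\sigma,\qquad |e|\le2B/\sigma,\qquad 0.9B^4\le M\le B^4,$$
and that the ends lie within $2B^3$ of $\pm k\sigma$. The bath is *new* if $\|h'''\|_\infty\le B^2/\sigma$, $|e|\le B/\sigma$, $M=B^4$, and the ends lie within $B^3$ of $\pm k\sigma$.

A *remnant of level $k$* is a pair supported in $[-4^k,4^k]$ such that each law is within a factor $8^k$ of a unimodal sequence and $M\ge W(\mu,\nu)+\alpha+\beta$.

Put $\varepsilon=k^4B^2/\sigma$. We use four elementary facts.

**(F1)** *In (1), $|h(x)|+|h'(x)|\le CB^2(1+|x|)^3/\sigma$. Hence $|h(s/\sigma)+e(s)|\le\varepsilon$.*

Write $h$ as a quadratic plus its Taylor remainder. The moments of $\mu$ of orders $0,1,2$ give a linear system for the coefficients of the quadratic. Its matrix is the Gaussian Gram matrix of $1,x,x^2$, up to $o(1)$. Its right side is $O(B^2/\sigma)$, since Riemann sums and tails contribute $O(\alpha/\sigma)$.

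**(F2)** *Suppose a measure is $(1+o(1))\alpha\gamma_\sigma$ on the lattice points of $[-\sigma,\sigma]$. Its integrals of $1,s/\sigma,s^2/\sigma^2$ can be changed by any prescribed amounts of size at most $\zeta$, by multiplying it there by $1+O(\zeta)$.*

Use a quadratic multiplier. Again the Gram matrix has bounded inverse.

**(F3)** *Suppose $\mu(s)$ is proportional to $\omega(s)\gamma_\tau(s-c)(1+O(\varepsilon))$, with $\tau\asymp\sigma$ and $s-c=O(k\sigma)$ on the support. Then its quantiles are within $O(\varepsilon\sigma)$ of those of $N(c,\tau^2)$ conditioned on the convex hull of the support. The latter quantiles move by at most the largest displacement of $c$ and the two endpoints.*

The second assertion follows from monotonicity in these three parameters and translation equivariance. For the first, spread each atom over its lattice cell, shortening the two end cells by the factors $\omega$. The resulting density is $1+O(\varepsilon)$ times a conditioned Gaussian density $F'$. This perturbation changes $\ln(F/(1-F))$ by $O(\varepsilon)$. The derivative of $\ln(F/(1-F))$ is at least $1/(C\tau)$, because $\min(F,1-F)\le C\tau F'$. The assertion follows.

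In particular, the two laws of a bath satisfy $W\le5B^3$.

**(F4)** *Suppose $\mu$ has $n$ atoms and is within a factor $A$ of a unimodal sequence. Then $\min(u,1-u)\le nA^2\mu(s)$ for every $u$ in the closed quantile interval of $s$.*

Indeed, all atoms on one side of $s$ have mass at most $A^2\mu(s)$.

### 3.2 Splitting and creation

**Lemma 6.** *Let $\mu^*,\nu^*$ have mean $0$ and the same variance $\sigma^2\asymp2^k$. Suppose each law*

- *is supported in $[-4^k/2,4^k/2]$ and is within a factor $2$ of a unimodal sequence;*
- *gives mass at most $e^{-0.54k^2}$ to $\{|s|>1.05k\sigma\}$;*
- *has the form (1) on $\{|s|\le1.05k\sigma\}$, with $\omega=1$, $\|h'''\|_\infty\le(B^2-1)/\sigma$ and $|e|\le B/(2\sigma)$.*

*Then $(\mu^*,\nu^*)$ is a mixture of translates of two pairs. The first satisfies the bounds for a new bath of level $k$, with variance $\sigma^2(1+O(2^{-k}))$. The second has weight at most $e^{-k^2/3}$. It is a remnant of level $k$ for any tolerance at least $W(\mu^*,\nu^*)+2B^3$.*

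*Proof.* Put $u_0=\Phi(-k)$ and $\bar u=\min(u,1-u)$. The proof of (F1) applies, since the omitted tails are negligible. By (F3) and its proof, both quantile functions equal
$$\sigma\Phi^{-1}(u)+O(\varepsilon\sigma)\qquad\text{when }\bar u\ge2^{-10k}u_0.\tag{2}$$

Let $\chi(u)=1$ for $\bar u\le u_0$, and $\chi(u)=\min(1/\sigma,u_0/\bar u)$ otherwise. Let $\mu^\circ,\nu^\circ$ be the images of $\chi(u)\,du$ under the two quantile functions. They have the same mass, which lies between $u_0$ and $Ck^2u_0$. After normalisation, their $W$-distance is at most $W(\mu^*,\nu^*)$.

By (2) and the support bound, their integrals of $s/\sigma$ and $s^2/\sigma^2$ differ by $O(k^3\varepsilon u_0)$. By (F2), we can remove both differences by adding to $\mu^\circ$ a signed measure of mass zero. This correction is supported in $[-\sigma,\sigma]$ and bounded by $Ck^3\varepsilon u_0\mu^*$. Since $\mu^\circ\ge u_0\mu^*$ on $[-2\sigma,2\sigma]$, it changes atoms by a factor $1+o(1)$ and moves quantiles by at most $Ck^3\varepsilon\sigma\le B^3$.

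Before the correction, (F4) gives
$$4^{-k-1}\min(\mu^*(s),u_0)\le\mu^\circ(s)\le Ck^2\min(\mu^*(s),u_0).$$
Thus the corrected measures, normalised and centred, form a remnant.

The complementary measures also have equal masses and equal first and second moments. Each is $1+O(1/\sigma)$ times the original law restricted to the quantile range $(u_0,1-u_0)$. The two partially retained atoms give the factors $\omega$, and (2) locates them. Normalisation, centring and the change of variance have effects of order $e^{-k^2/3}$. The slack in the hypotheses therefore gives the bounds for a new bath. ∎

**Creation.** Take $2^k$ raw leaves. Their sums are centred binomial variables with $\sigma^2=2^k$. Stirling's formula gives (1) with $h=0$ and $e=O(k^3\alpha/\sigma)$ on the required range. Bernstein's inequality gives the tail bound, so Lemma 6 applies.

The label consists of the mixture component and an independent uniform permutation of the leaves. Given the number of ones, place them first in the permuted order. This is a step with monotone maps. It outputs a new bath or, with probability at most $e^{-k^2/3}$, a remnant with infinite tolerance.

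### 3.3 Merging

**Lemma 7.** *Two baths of level $k$ admit a step with at most $2^{Ck}$ labels. It outputs a new bath of level $k+1$, with monotone maps, or a remnant of level $k+1$. The latter has probability at most $e^{-(k+1)^2/400}$.*

*Proof.* Put $\sigma^2=\sigma_1^2+\sigma_2^2$, $\lambda_i=\sigma_i^2/\sigma^2\in[0.49,0.51]$ and $\tau=\sigma_1\sigma_2/\sigma$. Let $\mu^*=\mu_1*\mu_2$ and $\nu^*=\nu_1*\nu_2$. Then $W(\mu^*,\nu^*)\le10B^3$.

The sequences $\omega_i\alpha\gamma_{\sigma_i}$ are log-concave, and so is their convolution. Hence $\mu^*$ is within a factor $2$ of a unimodal sequence, and $\mu^*\le2\alpha\gamma_\sigma$.

*The law of the sum.* We have
$$\gamma_{\sigma_1}(y)\gamma_{\sigma_2}(s-y)=\gamma_\sigma(s)\gamma_\tau(y-\lambda_1s).$$
Call $s$ *central* if $|s|\le1.1k\sigma$. If $s$ is central and $|y-\lambda_1s|\le0.2k\tau$, then $y$ and $s-y$ are interior points of the two supports.

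Let $r_i=h_i(\cdot/\sigma_i)+e_i$, extended by zero off the support. With $y$ running over the full lattice, put
$$g_s(y)=\alpha\gamma_\tau(y-\lambda_1s),\qquad A_s(x)=\sum_{y\le x}g_s(y)(1+r_1(y))(1+r_2(s-y)).$$
For central $s$,
$$\sum_{y\le x}\frac{\mu_1(y)\mu_2(s-y)}{\alpha\gamma_\sigma(s)}=A_s(x)+O(e^{-k^2/50}).\tag{3}$$
Take $x=\infty$, expand the product, and replace the smooth sums by integrals. The error is $O(\varepsilon^2+\varepsilon\alpha/\sigma)=O(1/\sigma)$. Thus $\mu^*=\alpha\gamma_\sigma(1+h(s/\sigma)+O(1/\sigma))$, where, for $Z$ standard normal,
$$h(x)=\sum_{i=1}^2\Bigl[\mathbb E\,h_i\bigl(\sqrt{\lambda_i}\,x+\sqrt{1-\lambda_i}\,Z\bigr)+\sum_y\alpha\gamma_\tau(y-\lambda_i\sigma x)e_i(y)\Bigr].$$
Since $\sum\lambda_i^{3/2}/\sigma_i=1/\sigma$,
$$\|h'''\|_\infty\le(B^2+CB)/\sigma\le(B_{k+1}^2-1)/\sigma.$$
So Lemma 6 applies at level $k+1$.

*The step.* Draw $u$ uniformly from $(0,1)$. Let $s_1$ be the $u$-quantile of the conditional law of the first summand, given the sum $s$, and put $s_2=s-s_1$. Define $t_1,t_2$ using the same $u$. These maps depend on $u$ only through a partition into at most $2^{Ck}$ intervals.

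If $|\Phi^{-1}(u)|>k/10$, output $(\mu^*,\nu^*)$ as a remnant. Otherwise output one of the two components from Lemma 6, chosen with its mixture weight. Give every remnant tolerance $B^4/3$. Properties (S1) and (S2), and the probability bound, are immediate.

By (F3), for all $s,t,u$,
$$|s_i-t_i|\le2|s-t|+5B^3.$$
This proves (S3) for remnants. For central $s$ and $|\Phi^{-1}(u)|\le k/10$, (F3) gives
$$s_1=\lambda_1s+\tau\Phi^{-1}(u)+O(\varepsilon\sigma).\tag{4}$$
On an output bath we therefore have $|s_i-t_i|\le0.51|s-t|+B^3$. Since $B_{k+1}/B_k\to1$, (S3) holds there too.

*Monotonicity.* Let $F_s$ be the conditional distribution function of the first summand. We claim that $F_{s+\alpha}(x)\le F_s(x)$ when $s,s+\alpha$ are central and $|x-\lambda_1s|\le0.11k\tau$.

Suppose first that $x\le\lambda_1s$. Then $\sum_{y\le x}g_s(y)\le C(\sigma/\alpha)g_s(x)$. Expand $A_{s+\alpha}(x)-A_s(x)$ into four terms.

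- The term containing neither $r_i$ is $-(\lambda_1+o(1))g_s(x)$, and all its summands have the same sign.
- The term containing only $r_1$ is consequently $O(\varepsilon g_s(x))$.
- So is the term containing only $r_2$. To see this, substitute $y'=s-y$, which moves the shift onto the Gaussian weight and adds one boundary term.
- The term containing $r_1r_2$ is $O(\varepsilon^2(\sigma/\alpha)g_s(x))=o(g_s(x))$.

The error in (3) is also $o(g_s(x))$. Hence the left side of (3) decreases by a relative amount at least $c\alpha/\sigma$. The same expansion at $x=\infty$ shows that the normalising sum changes by only $o(\alpha/\sigma)$. This proves the claim for $x\le\lambda_1s$. For $x>\lambda_1s$, apply the same argument to the sum over $y>x$.

Exchanging the two summands gives $F_s(x)\le F_{s+\alpha}(x+\alpha)$ as well. By (4), increasing $s$ by $\alpha$ therefore increases $s_1$ by $0$ or $\alpha$. ∎

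### 3.4 Absorption

**Lemma 8.** *A new bath of level $K$ can absorb, in succession, up to $K$ remnants of levels at most $K^{2/3}$. Each absorption is a step with monotone maps and at most $2^K$ labels. Its output is always a bath of level $K$.*

*Proof.* Let $\mu$ be a law of the current bath, with variance $\sigma^2$. Let $\mu_0$ be the corresponding law of a level-$k$ remnant, with variance $v$ and distribution function $F$. We decompose $\mu\otimes\mu_0$ into laws on monotone lattice paths $\{(s,x)\}$, on each of which $s+x$ has mean $0$ and variance $\sigma^2+v$. Equivalently, each piece must annihilate
$$\psi(s,x)=\Bigl(\frac{s+x}{\sigma},\ \frac{(s+x)^2-\sigma^2-v}{\sigma^2}\Bigr).$$
We call the set of points with second coordinate $x$ *row $x$*.

Let $s_\pm$ be lattice points nearest to $\pm\sigma$. For consecutive rows $x,x+\alpha$, consider the two paths
$$\{(s,x):s\le s_\pm\}\cup\{(s,x+\alpha):s\ge s_\pm\},$$
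with weight $\mu(s)$ at each point. By (F2), multiplication by $1+O(4^k/\sigma)$ turns these weights into probability laws $\pi_{x,\pm}$ that annihilate $\psi$. The integral of $\psi$ over the lower row of $\pi_{x,\pm}$ is
$$\int_{-\infty}^{\pm1}(y,y^2-1)\gamma_1(y)\,dy+o(1)=\gamma_1(1)(-1,\mp1)+o(1).\tag{5}$$

Put
$$J_x=\sum_{y\le x<y'}\mu_0(y)\mu_0(y')(y'-y).$$
The integral of $\psi$ against $\mu\otimes\mu_0$ over the rows up to $x$ is
$$\sum_{y\le x}\mu_0(y)\Bigl(\frac y\sigma,\frac{y^2-v}{\sigma^2}\Bigr)=\frac{J_x}\sigma\bigl(-1,O(4^k/\sigma)\bigr).\tag{6}$$
Thus (6) is a combination of the two vectors (5), with positive coefficients $c_{x,\pm}=O(J_x/\sigma)$. By (F4),
$$J_x\le2\cdot4^kF(x)(1-F(x))\le2^{Ck}\min(\mu_0(x),\mu_0(x+\alpha)).$$

Subtract $\sum c_{x,\pm}\pi_{x,\pm}$ from $\mu\otimes\mu_0$. The remainder on row $x$ is $\mu_0(x)\mu(s)(1+O(2^{Ck}/\sigma))$, so it is positive. By construction, it integrates $\psi$ to zero over every initial set of rows, and hence over each row. Its normalised rows, together with the $\pi_{x,\pm}$, give the required decomposition.

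Lay out the weights of these pieces on $(0,1)$ in increasing order of rows, putting $\pi_{x,\pm}$ between rows $x$ and $x+\alpha$. The piece at $u$ uses only rows within $\alpha$ of $F^{-1}(u)$. Do the same on the second side, and select both pieces by one uniform $u$. The two remnant coordinates then differ by at most $W(\mu_0,\nu_0)+\alpha+\beta$. Parametrise each path by the sum of its coordinates, and lower the bath's tolerance by $2\cdot4^k$. This gives (S1)–(S3), with monotone maps.

The output has the form (1), with the same $h$ and the same end factors. The variance increases by $v\le16^k$, the ends move by $O(4^k)$, and $e$ changes by $O(K2^{Ck}/\sigma)$. Since $K^22^{CK^{2/3}}=o(B_K)$, the slack in the bounds for a new bath covers all $K$ absorptions. ∎

Along the history of a bath, the relative changes in $\sigma^2/2^k$ total $O(2^{-k/2})$ at level $k$, apart from averaging in merges. These errors are summable. As the initial level is large, all baths constructed below stay in the required variance window.

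### 3.5 Proof of Proposition 5

Each node carries a list of pairs, obtained initially by combining the lists of its children. Below height $j_0$ the lists contain only raw leaves, and the proposition is trivial. At height $j\ge j_0$, put $K_j=\lfloor j^{0.9}\rfloor$ and do the following, making all choices by a fixed rule.

1. Form as many groups of $2^{K_j}$ raw leaves as possible while leaving at least $4\cdot2^{j^{0.9}}$ of them. Apply creation to each group.
2. If the first creation produced a bath, let it absorb four remnants of each level $k\le K_j^{2/3}$, or all of them if there are fewer.
3. Merge baths of equal level until there is at most one bath of each level.

There is always at least one group, and there are at most twelve when $j>j_0$. At most $5\cdot2^{j^{0.9}}$ raw leaves remain. A pair of level $k$ involves between $2^k$ and $2^{k+1}$ leaves.

The node's label records the labels of these steps. Let $P_z,Q_z$ be the images of the products of the listed laws under the composed maps. Let $R_z$ be the image of the set where every listed pair satisfies its tolerance. Property 1 follows from (S1) and (S3). A creation has at most $2(2^{K_j})!$ labels, and each other step has at most $2^{Cj}$. There are $O(j)$ steps when $j>j_0$ and $O(2^{j_0-K_{j_0}})$ when $j=j_0$. This proves Property 2.

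Fix $k$, and let $N_j$ count the level-$k$ remnants left in a list of height $j$. We claim that
$$\mathbb E e^{N_j}\le2e.\tag{7}$$

If $k>K_j^{2/3}$, at most $2^j$ steps in the tree could produce such a remnant. Each does so with conditional probability at most $e^{-k^2/400}\le e^{-cj^{1.2}}$. This gives (7).

Suppose $k\le K_j^{2/3}$. If $j=j_0$, then $N_j=0$. Otherwise, at most one merge at the current node has output level $k$, as in binary addition with carries. Thus
$$N_j\le(N'+N''-4)^++1$$
unless the first creation fails, in which case $N_j\le N'+N''+1$. Here $N',N''$ are independent copies of $N_{j-1}$, independent of that creation. By induction,
$$\mathbb Ee^{N_j}\le e\bigl(1+(e^{-4}+e^{-K_j^2/3})(2e)^2\bigr)\le2e.$$

Consequently, except with probability $2^{-j^{1.15}}$, the list has no remnant above level $j^{0.6}$ and at most $j^2$ remnants of each level. Assume this holds.

A word determines its coordinate in every listed pair, by (S2). By monotonicity, moving the coordinate of a bath by one spacing changes either one leaf or only leaves of one absorbed remnant. Such a remnant has at most $2^{1+j^{0.6}}$ leaves. Therefore the number of undetermined coordinates is at most
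$$5\cdot2^{j^{0.9}}+(j^3+jB_j^4)\,2^{1+j^{0.6}}\le D_j.$$
By (S2), $S(\xi)-T(\eta)$ is the sum of $s-t$ over the list. The tolerances of the baths and the supports of the remnants and raw leaves bound this by $D_j$ in absolute value. The support sizes are products over the list and obey the stated bound too. ∎

## 4. Proof of Theorem 4

Write $f=-\log P$ and $g=-\log Q$, extended additively to words. We first treat two cases.

- **Case I.** The variances agree, and every value of $f$ is at distance at least $m^{-C}$ from every value of $g$. We prove the bound with $\delta=0$.
- **Case II.** There is no further assumption. We prove the bound with $\delta=1/2$.

Section 4.5 removes the separation assumption. We write $\Lambda$ for any bound of the form $2^{C(j^{0.9}+\log^3m)}$, where $j$ is the height of the whole tree.

### 4.1 Labels

In Case I, consider the cone of pairs of nonnegative measures, on the values of $f$ and of $g$, with equal moments of orders $0,1,2$. An extreme ray has at most four atoms in total. By the Vandermonde determinant it has exactly four, say $t_1<\dots<t_4$. They alternate between the two sides and have masses proportional to $\prod_{l\ne i}|t_i-t_l|^{-1}$.

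Hence the two information laws are a common mixture of at most $m^C$ *types*. Given its type, each information takes two values, with probabilities at least $m^{-C}$, and the two sides have equal mean and variance. Record these values by bits $\xi,\eta$. Proposition 5 applies to every type with $j_0=O(\log^3m)$. On leaves of one type, $f-g$ is $S-T$ multiplied by a constant of size $O(m)$.

Give the leaves of the main tree independent types. Inside it, build *type trees*: at each main node, join trees of equal type and height until no such two remain. Label these trees by Proposition 5. The label of a main leaf is its type. The label of any other main node is the list of labels of the type-tree nodes formed there.

For a labelling $z$ of a main block, let $w(z)$ be its probability. Define $P_z,Q_z,R_z$ as products over its maximal type trees. The averaging, nesting and coupling assertions of Property 1 still hold. Let $n_i$ bound the number of labels available at a main node of height $i$. We may take $n_0\le m^C$ and
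$$\log n_i\le\min(Ci^22^i,\ m^CiD_i)\qquad(i\ge1).\tag{8}$$

In Case II, take all labels, and $\xi,\eta$, to be constant.

### 4.2 Encoding one side by fair bits

We recall Knuth–Yao coding [7]. A countable law has a prefix code in which an outcome has one codeword of length $t$ for each term $2^{-t}$ in the binary expansion of its probability. Fix such a code for every law. Reading fair bits until a codeword is complete samples the law. If $N$ outcomes carry all but mass $\zeta$, the number of bits read exceeds $t$ with probability at most $N2^{-t}+\zeta$.

Split each level set of $f$ into groups of size $2^{\lfloor c_0m/2\rfloor}$ and fewer than that many leftover singletons. A symbol becomes a pair consisting of its group $\rho$ and its index in the group. Call the index its *supply*. Given $\rho$, the supply is a string of fair bits. It is empty with probability at most $2^{-cm}$.

Every node $u$ has a *task*, which consumes a string $a_u$ and produces a label and a string $c_u$. The tasks are defined from the leaves upwards.

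The *payload* of a leaf is $\rho$, with reference law its conditional law given the type and $\xi$. The payload of a node with children $u',u''$ is $(a_{u'},a_{u''})$, with reference law $\kappa_{u'}\otimes\kappa_{u''}$, where $\kappa$ is defined below. The task samples the following pair.

1. The label of $u$ is drawn from its conditional law given $\xi$ on the block and the labels below. At a leaf, the type is drawn conditionally on $f$, and this also determines $\xi$.
2. The string $c_u$ is drawn among the codewords of the payload, in the code of its reference law, with probability proportional to $2^{-|c_u|}$.

This pair is sampled by its own Knuth–Yao code, and $a_u$ is the codeword read. Let $\kappa_u$ be the conditional law of that codeword given the sampled pair and everything below.

The labels, $\xi$, and the strings $c_v$ at and below $u$ determine all payloads at and below $u$, and also $\kappa_u$. Indeed, one decodes them successively from the leaves.

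The number $2^{-|a_u|}$ is the product of three factors: the conditional probability of the label, $2^{-|c_u|}$ divided by the reference probability of the payload, and $\kappa_u(a_u)$. Multiplying over a block, the factors telescope:
$$\prod_{\text{leaves}}P(\rho)\prod_{v\le u}2^{-|a_v|}=w(z)P_z(\xi)\,\kappa_u(a_u)\prod_{v\le u}2^{-|c_v|}.\tag{9}$$
Both sides of (9) define probability laws, and the encoding is injective. So, conditionally on all labels and $\xi$, the strings $c_v$ are successive fair-bit samples from their codes.

For each label, the $t+1$ shortest choices of $c_u$ carry all but $2^{-t}$ of its conditional mass. Hence, at height $i$,
$$\mathbb E\bigl[2^{|a_u|/2}\mid\text{everything below}\bigr]\le Cn_i.\tag{10}$$

**Paying for the tasks.** Put
$$d_i=2\log(Cn_i)+i^2,\qquad r_i=\Bigl\lceil\sum_{l>i}2^{i-l}(d_l+5)\Bigr\rceil.$$
Then $2r_{i-1}\ge r_i+d_i+4$ and $r_i\ge i^2$. By (8), $r_i\le\Lambda$ for $i\le j$. Splitting the sum at $l=C\log^3m$ gives $r_0+d_0\le(\log m)^C$.

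Each node keeps a *stock* string and a *debt* string. At a leaf these start as the supply and $a_u$. At an internal node, concatenate the children's stocks, and concatenate their debts followed by $a_u$. We require that one of the two strings be a prefix of the other, and cancel the common prefix. If more than $r_i$ stock bits remain, remove the excess suffix and call it $e_u$. Otherwise $e_u$ is empty. The node is *solvent* if no debt remains.

A *half-transcript* consists of a word $x$ and task codewords $(a_u)$ satisfying these requirements. To sample one, draw $x$ from the product law. At each node, feed the stock to the unfinished tasks in post-order (left subtree, right subtree, node). At the root, finish any remaining tasks with fresh fair bits.

Every bit read is fair and previously unread, so (9) and (10) apply. Given the groups and all the $a_v$, the unread strings $e_v$ are independent and uniform of their respective lengths.

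Let $b_u$ be the stock length minus the debt length. At an internal node,
$$b_u=\min(r_i,\ b_{u'}+b_{u''}-|a_u|).$$
We claim that $\mathbb E2^{-b_u/2}\le2^{1-r_i/2}$. At a leaf the left side is at most $2^{-r_0/2}+2^{-cm+d_0/2}$, which suffices for large $m$. At an internal node, independence and (10) give the bound $2^{-r_i/2}+2^{2-r_{i-1}+d_i/2}$, which also suffices. Thus
$$\mathbb P(u\text{ is insolvent})\le2^{1-i^2/2}.\tag{11}$$

Define the *output* of $u$ to be the concatenation $c_ue_{u'}e_{u''}$, or just $c_u$ at a leaf. Decoding $c_u$ reveals the lengths of $e_{u'}$ and $e_{u''}$. We have proved:

**(∗)** *Conditionally on all labels and $\xi$, the outputs are successive fair-bit samples from prefix codes. The code at $u$ depends only on the labels and $\xi$ in its block, and on the outputs strictly below $u$.*

Let $L_u$ be the total output length at and below $u$. The total supply length in the block is $\sum_{v\le u}(|a_v|+|e_v|)+b_u$. Taking logarithms in (9) gives
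$$L_u=f(x_u)+\log w(z)+\log P_z(\xi)+\log\kappa_u(a_u)-|e_u|-b_u,\tag{12}$$
where $x_u$ is the word on the block. At a solvent internal node, the last three terms are bounded by $\Lambda$ in absolute value. This uses $\kappa_u(a_u)\ge2^{-|a_u|}$ and $|a_u|,|e_u|\le2r_{i-1}$.

Make the same construction for $Q$, with $\eta$ and output lengths $L'_u$.

### 4.3 Matching the two sides

Keep a queue of output bits for each side. At a node, concatenate the children's queues and the node's output. Require that one side's queue be a prefix of the other's, and cancel the common prefix.

A *transcript* is a pair of half-transcripts that have the same labels, satisfy $(\xi,\eta)\in R_z$, and meet this requirement at every node. Let $G_j$ consist of the pairs $(x,y)$ that occur in transcripts of height $j$. Transcripts restrict to subtrees, so these relations are nested.

To construct a coupling on $G_j$, sample the labels, and then $(\xi,\eta)$ from a coupling on $R_z$. Generate the outputs from the leaves upwards. At a node, while both sides have an unfinished output in its subtree, toss a coin and append it to the first unfinished output, in post-order, on each side. At the end, finish the remaining outputs with independent coins.

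By (∗), each side has the correct conditional law. Complete each half-transcript according to its conditional law given the data generated so far. This produces a random transcript whose words have the required product marginals. Hence $(G_j)$ is a scheme.

### 4.4 Counting undetermined coordinates

Put $h=\lceil j^{0.9}\rceil$. Consider the event that all type-tree nodes of height at least $h$ have good labellings, and that every main node $u$ of height $i\ge h$ satisfies the following on both sides:

- it is solvent;
- $-\log P_z(\xi)\le\log|\operatorname{supp}P_z|+j^2$;
- $|f(x_u)-2^iH(P)|\le C_0mj2^{i/2}$.

By Proposition 5, (11), counting, and Hoeffding's inequality, this event fails with probability at most $C2^{j-h^{1.15}}\le2^{-j^{1.03}}$ for large $j$. Assume it holds.

A main block has at most $m^C(j+1)$ maximal type trees, and those of height below $h$ can be bounded trivially. Subtracting the two versions of (12) therefore shows, for nodes of height at least $h$, that
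$$|L_u-L'_u|\le\Delta,\qquad \Delta=\begin{cases}\Lambda&\text{in Case I},\\ \Lambda2^{j/2}&\text{in Case II}.\end{cases}$$
The left side is exactly the number of uncancelled output bits at $u$.

Compare our transcript with any other transcript having the same $x$. Since the root is solvent, $x$ determines all tasks on its side. So the two transcripts have the same labels, the same $\xi$, and the same $P$-outputs. Their words $\eta$ agree outside a set $E$ of at most $\Lambda$ leaves, which does not depend on the second transcript.

The complement of $E$ is a union of at most $1+j|E|$ blocks. Discard those of height below $h$, and let $u$ be the root of one of the others.

Inside this block, the two transcripts cancel the same bits of the same $Q$-outputs. This follows by induction on the cancellations. The next bit belongs to the first unfinished output. Its code depends only on the common labels, the common $\eta$, and completed outputs below it. The prefix property determines when that output is complete, and the bit's value is supplied by the common $P$-queue.

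Mark the nodes whose $Q$-output still has an uncancelled bit at $u$. There are at most $\Delta$ of them. Apart from marked leaves, the block is covered by at most $1+2j\Delta$ subtrees with no marked node. In each such subtree, all $Q$-outputs agree in the two transcripts.

Decoding shows that their groups $\rho$ agree, as do their strings $a_v,e_v$ strictly below the subtree's root. So their supply bits agree, except possibly those in the stocks of that root's two children. These involve at most $\Lambda$ leaves.

All the exceptional sets depend only on the first transcript. Thus $x$ leaves at most $\Lambda\Delta$ coordinates undetermined, after enlarging the constant in $\Lambda$. The argument for $y$ is symmetric. Bounded $j$ is covered by increasing $C_\epsilon$. This proves Cases I and II.

### 4.5 Removing the separation assumption

Suppose $V(P)=V(Q)=v\ge1$, and let $H$ be the common entropy. Let $t_1$ be one less than the smallest information value of $P,Q$, and let $t_3$ be one more than the largest. Choose $t_2$ within $m^{-2}$ of $H$ and at distance at least $m^{-C}$ from all those values.

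Lagrange interpolation gives weights $w_i$ at the $t_i$ with total mass $1$, mean $H$ and variance $v$. For example,
$$w_1=\frac{v+(H-t_2)(H-t_3)}{(t_1-t_2)(t_1-t_3)},\qquad w_2=\frac{\mathbb E[(f-t_1)(t_3-f)]}{(t_2-t_1)(t_3-t_2)}.$$
All three weights are at least $c/m^2$.

Put $N_i=\lceil w_i2^{t_i}\rceil$. The map
$$(t_i)\longmapsto\Bigl(\sum_iN_i2^{-t_i}t_i^l\Bigr)_{l=0,1,2}$$
misses $(1,H,v+H^2)$ by at most $2^{-cm}$. Up to fixed invertible row operations, its Jacobian is a Vandermonde matrix times $\operatorname{diag}(N_i2^{-t_i})$. The inverse Jacobian, and the second derivatives nearby, are bounded by $m^C$. The quantitative inverse function theorem therefore gives an exact solution after an exponentially small change of the $t_i$.

Let $P'$ have $N_i$ atoms of mass $2^{-t_i}$. It has size $m$, with adjusted constants, and both $(P,P')$ and $(P',Q)$ fall under Case I. Compose their relations and glue their couplings. This is a scheme for $(P,Q)$.

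With the required probability, $x$ determines the middle word outside a set $E$ of at most $2^{\epsilon j+C_\epsilon\log^3m}$ coordinates. Partition the complement into at most $1+j|E|$ blocks. Those of height below $\epsilon j$ have at most $2^{\epsilon j}$ leaves each. Apply Case I, with a sufficiently small parameter, simultaneously to all higher blocks of the middle word, using a union bound. At most $2^{3\epsilon j+C_\epsilon\log^3m}$ coordinates of $y$ remain undetermined. The reverse direction is identical. This proves Theorem 4. ∎

## 5. Proof of Theorem 1

Say that an isomorphism has *deficit* $\delta$ if it and its inverse have the following property. For all $\epsilon,A>0$, with probability $1-O(n^{-A})$, at most $n^{d\delta+\epsilon}$ sites of $[-n,n]^d$ have coding radius greater than $n$. By stationarity this implies
$$\mathbb P(R>n)\le n^{-d(1-\delta)+o(1)}.$$

**Lemma 9.** *Deficits add under composition.*

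*Proof.* Let $\phi,\psi$ have deficits $\delta_1,\delta_2$. If $\psi\phi$ has radius greater than $2n$ at $i$, then either $R_\psi(i)>n$, or some $i'$ with $|i-i'|\le R_\psi(i)\le n$ has $R_\phi(i')>n$.

With probability $1-O(n^{-A})$, a box of radius $3n$ contains $O(n^{d\delta_1+\epsilon})$ such sites $i'$. Apply the bound for $\psi$ around every site of this box, at every dyadic scale between $n^\epsilon$ and $n$. A union bound shows that each $i'$ affects at most $n^{d\delta_2+C\epsilon}$ sites $i$. The same argument applies to the inverses. ∎

### 5.1 Shifts with a common marker

Say that $p,q$ *share a marker* if there are words $a^{L-1}b$ and $a'^{\,L-1}b'$ in their respective alphabets, with $a\ne b$, $a'\ne b'$ and $L\ge3$, that have the same probability $\rho$. We also require that $(1-2\rho)^L\ge1/2$, that $1-2\rho>\max(p_{\max},q_{\max})$, and that in at least one of the words the two letters have different probabilities.

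**Lemma 10.** *If $p,q$ share a marker and have equal entropy, there is an isomorphism of deficit $1/2$. If their variances also agree, there is one of deficit $0$.*

*Proof.* Read the markers along lines parallel to the first axis. Occurrences cannot overlap, so the two marker fields have the same law. Given the markers, the words between successive markers, called *fillers*, are independent. A filler of length $\ell$ has law $P_\ell$ or $Q_\ell$, the product law conditioned to avoid the marker.

*The filler laws.* Let $A_\ell(t)$ be the sum of $p(x)^t$ over marker-free words of length $\ell$. Then
$$A_\ell(t)=\Bigl(\sum_ip_i^t\Bigr)A_{\ell-1}(t)-\rho^tA_{\ell-L}(t),$$
with $A_0=1$ and $A_\ell=0$ for $\ell<0$. Differentiating at $t=1$ shows that $P_\ell,Q_\ell$ have equal entropy. If $V(p)=V(q)$, they also have equal informational variance.

Induction gives $A_\ell(1)\ge(1-2\rho)A_{\ell-1}(1)$. Hence all their information values lie in $[c\ell,C\ell]$.

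When the variances agree, they are bounded below uniformly in $\ell\ge1$. To see this, use the side where the marker's letters have different probabilities. The case $\ell=1$ is clear. For $\ell\ge2$, compare the words $abx$ and $bbx$ with $x$ marker-free. Both families have probability bounded below, and corresponding words have a fixed nonzero information difference.

So for a fixed large power $N$ of $2$, Theorem 4 applies to $(P_\ell^{\otimes N},Q_\ell^{\otimes N})$, uniformly in $\ell\ge1$, with $m=N\ell$ and the desired $\delta$.

*Arranging fillers into trees.* This construction uses only the markers. At each large stage $t$, let $k_t$ be the largest integer with $\rho^{k_t}\ge t^42^{-dt}$. A *centre* is a site where $k_t$ consecutive markers begin. Fillers of length between $1$ and $t^2$ take part, entering as one-leaf trees. The *anchor* of a tree is the first site of its first filler.

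Assign each anchor to the nearest centre within distance $2^t$, if there is one. At each centre, join trees with the same filler length and height until no such two remain. Break all ties lexicographically. By induction, after stage $t$ every tree has diameter $O(2^t)$ and is determined by the markers within distance $O(2^t)$.

On a tree with $N2^j$ fillers use the relation $G_j$, and output every filler that it determines. Send markers to markers. Nesting makes these outputs consistent from stage to stage. Use the same procedure in the reverse direction.

*The deficit.* Choose $t$ with $2^t\asymp n$, so that outputs at stage $t$ have radius at most $n$. The sites split into $O(t)$ classes, within each of which the events of being a centre are independent. Filler lengths have exponential tails. So, except with probability $e^{-ct^2}$, the following hold in a box of radius $Cn$:

- all fillers have length at most $t^2$;
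- every site has a centre within distance $2^t$;
- there are at most $t^6$ centres.

Then at most $t^{10}$ trees meet $[-n,n]^d$, each with $O(n^d)$ fillers. Bound trees of height below $\epsilon t$ trivially. Apply Theorem 4 to the others, conditionally on the markers and with an arbitrarily small parameter. Since $\log^3m=o(t)$, this gives the bound defining deficit $\delta$. In particular, every site is almost surely determined.

*The maps are inverse isomorphisms.* Call them $\phi$ and $\psi$. They are equivariant by construction. At stage $t$, identify the two marker fields and use the scheme's couplings independently on the trees. Couple the remaining fillers independently. This gives a coupling $(X,Y^t)$ with the exact marginals $B_d(p)$ and $B_d(q)$.

On any fixed finite set, $Y^t=\phi(X)$ and $X=\psi(Y^t)$ with probability tending to one. Hence both maps preserve the measures. Since they are finitary, it also follows that $\psi\phi$ and $\phi\psi$ are the identity almost everywhere. ∎

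### 5.2 An intermediate vector

**Lemma 11.** *Suppose $H(p)=H(q)$ and $q$ is not a permutation of $p$. After possibly exchanging $p$ and $q$, there is a vector $r$ with $H(r)=H(p)$ and $V(r)=V(p)$ that shares a marker with each of them.*

*Proof.* Vectors of the form $(a,\dots,a,b)$ with $0<b\le a$ are determined by their entropy. Indeed, with $n$ copies of $a$, the entropy increases strictly from $\log n$ to $\log(n+1)$ as $b$ increases. We may therefore assume that $p$ is not of this form.

We first find a vector with the same $H,V$ as $p$ and at least three distinct masses. If $p$ itself does not qualify, it has three entries $a,b,b$ with $b<a$. Replace them by
$$a+u,\qquad b+t-\tfrac{u+\zeta}2,\qquad b-t-\tfrac{u+\zeta}2,\qquad\zeta.$$
For small $t$ and $\zeta>0$, the implicit function theorem gives a continuous $u=O(t^2+\zeta\ln(1/\zeta))$ that preserves the entropy.

Let $\Psi(x)=\int_0^x\ln(y/a)\ln(y/b)\,dy$. This is $x\ln^2x$ plus a linear combination of $x\ln x$ and $x$. The change in variance, in natural units, is therefore the change in $\sum\Psi(p_i)$, namely
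$$\Psi''(b)t^2+\Psi(\zeta)+O(u^2+\zeta^2+|t|^3).$$
Here $\Psi''(b)<0$ and $\Psi(\zeta)\sim\zeta\ln^2\zeta$. For small $\zeta$, the change is positive at $t=0$ and negative at $t=\zeta^{1/3}$. An intermediate $t$ gives the required vector.

At three distinct masses, the Jacobian of $(\sum r_i,\sum r_i\ln r_i,\sum r_i\ln^2r_i)$ is nonsingular. We can therefore append sufficiently small atoms and restore these three sums by adjusting those three masses. First append three small atoms of distinct masses. Then use only these three to compensate for two further atoms $\zeta_1,\zeta_2$.

For all sufficiently small $\zeta_1,\zeta_2$, this gives a vector $r$ with the correct $H,V$ and with a fixed largest mass $r_*>2^{-H}$.

Let $a$ be a least likely letter of $p$, so that $p_a\le2^{-H}<r_*$, and let $b$ be another letter. Set $\zeta_1=(p_a/r_*)^{L-1}p_b$. Define $\zeta_2$ from $q$ in the same way. Both tend to zero as $L\to\infty$. The $r$-words with probabilities $r_*^{L-1}\zeta_1$ and $r_*^{L-1}\zeta_2$ then provide the two shared markers. ∎

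If $q$ is a permutation of $p$, Theorem 1 is trivial. Otherwise take $r$ from Lemma 11. By Lemma 10, there is an isomorphism $B_d(p)\to B_d(r)$ of deficit $0$. There is also an isomorphism $B_d(r)\to B_d(q)$, of deficit $0$ if $V(p)=V(q)$ and of deficit $1/2$ in general. Lemma 9 completes the proof of Theorem 1. ∎
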